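\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Shape}{\mathsf{Shape}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Qs}{Q^{\parallel}}
\newcommand{\Rs}{R^{\parallel}}
\newcommand{\Rna}{R^{\mathrm{na}}}
\newcommand{\nn}[1]{\|#1\|_{\mathrm{rms}}}
\newcommand{\ruin}[1]{\par\smallskip\noindent\underline{\emph{#1}}.\ }

\title{On the power of unentangled quantum simultaneous messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that classical sampling simulates unentangled quantum simultaneous messages with polynomial overhead on every problem lifted with a three-bit index gadget and, up to an arbitrarily small constant loss of accuracy, on every Lipschitz XOR problem.
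We also prove Gavinsky's conjecture that the function Shape is hard for such messages: it requires $\Omega(\sqrt n)$ qubits, which is nearly tight.
\end{abstract}

\section{Introduction}

Quantum messages can be exponentially shorter than classical ones, and it is natural to ask how much of this advantage survives when the players can neither interact nor share entanglement.
This work gives two broad classes of problems on which at most a polynomial advantage survives.
We start with an informal description of the setting.

\begin{itemize}
\item In \emph{simultaneous message passing} (SMP), Alice holds $x$, Bob holds $y$, and each sends a single message to a referee, who has no input and must answer.
We allow shared randomness.
Unless stated otherwise, we do not allow shared entanglement.
\item A problem is \emph{lifted} if it is obtained from a problem $F$ about a string $z$ by letting $z_i=g(x_i,y_i)$ for a fixed \emph{gadget} $g$.
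It is an \emph{XOR problem} if $z=x\oplus y$.
\item The simplest SMP protocol for such a problem is \emph{sampling}: the players use their shared randomness to choose a few coordinates and forward these coordinates of their inputs.
This amounts to a classical non-adaptive query algorithm for $F$.
\end{itemize}

The following results show that quantum SMP can do much more than sample.

\begin{itemize}
\item In 2001 quantum fingerprints \cite{BCWW} solved equality at logarithmic cost, using no shared randomness.
\item In 2004 quantum and classical SMP were exponentially separated by a relation \cite{BJK}.
\item In 2016 the partial XOR function $\Shape$ was shown to be easy for quantum SMP \emph{with entanglement} and hard even for interactive classical protocols \cite{Gav16}.
\item In 2017 quantum SMP was exponentially separated from classical SMP with shared randomness by a partial function \cite{Gav17}.
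That paper also conjectured that $\Shape$ has no efficient quantum SMP protocol without entanglement.
\item In 2019 quantum SMP was exponentially separated from classical interaction by a relation \cite{Gav19}, and later by a total search problem \cite{GGJL}.
\item In 2026 a total function exhibited a quadratic advantage of quantum SMP over classical one-way communication \cite{Gav26b}.
\end{itemize}

Whether some \emph{function} is easy for quantum SMP and hard for classical interaction is a question that goes back at least to \cite{Gav17}.
In stronger quantum models, lifted problems and XOR problems with a gap are standard sources of such examples.

Another line of work relates the communication complexity of a lifted problem to the query complexity of $F$.
For randomised two-way protocols this was done with gadgets that grow with the input length \cite{GPW,CFKMP}.
Constant-size gadgets have been used to lift adversary bounds \cite{ABK}.
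In the one-way model they have been used for quantum protocols when $F$ is total, and for deterministic protocols when $F$ is partial \cite{MSS}.

\subsection{Our results}

Let $\Ind$ be the gadget in which Bob holds three bits and Alice points at one of them.
We prove that for \emph{every} relation $F$, a $k$-qubit SMP protocol for $F\circ\Ind$ yields a classical non-adaptive algorithm for $F$ with $k^{O(1)}$ queries (Theorem~\ref{thm:lifting}).
The bound does not depend on the input length.
For all partial Boolean functions $F$, the quantum SMP complexity of $F\circ\Ind$, its classical SMP complexity and the non-adaptive randomised query complexity of $F$ are therefore polynomially equivalent.

The same simulation applies to XOR problems that tolerate a little noise.
If $k$ qubits suffice to estimate a Lipschitz function of $x\oplus y$, then sampling $k^{O(1/\varepsilon)}$ coordinates suffices to estimate it with additional error $\varepsilon$ (Theorem~\ref{thm:xor}).

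Finally, we prove the conjecture of \cite{Gav17}: every quantum SMP protocol for $\Shape_n$ has cost in $\Omega(\sqrt n)$, whereas sampling achieves $O(\sqrt{n\log n})$ (Theorem~\ref{thm:shape}).

Thus neither of the two classes contains a super-polynomial advantage of quantum SMP, even over classical SMP.
We do not decide whether some function outside these classes separates quantum SMP from classical interaction.

The simulation is a Lindeberg-type replacement argument, as in the invariance principle \cite{MOO}.
It trades many weak signals for a few strong ones, as Ben-David and Blais \cite{BB} do for classical noisy queries.
Gibbs states serve as high-entropy approximators, as in \cite{LRS}, and the use of hypercontractivity for correlated sources goes back to \cite{AG76}.
The bound for $\Shape$ is proved separately.
It uses the hard distributions of \cite{Gav16}, the second-level Fourier analysis of XOR problems \cite{GRT,AG23}, matrix hypercontractivity \cite{BRW} and the random restrictions of \cite{CHHL}.

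\section{Models and conventions}

A problem assigns a set of correct answers to each input in its domain, so partial functions and relations are both covered.
In a quantum SMP protocol all three parties see the public coins.
For each value of the coins, Alice sends a possibly mixed state $\rho(x)$, Bob sends $\sigma(y)$, and the referee measures $\rho(x)\otimes\sigma(y)$.
We write $\Qs_\eta$ for the least total number of qubits that achieves error at most $\eta$ on the whole domain, and $\Rs_\eta$ for the classical analogue.
The quantity $\Rna_\eta(F)$ is the least worst-case number of bits read by a randomised algorithm for $F$ that has error at most $\eta$ and chooses all positions before reading any.
By default $\eta=1/3$.

All Hilbert spaces are finite-dimensional.
For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_1$ is the trace norm.
For a random operator $T$, put $\nn T=(\E\|T\|_1^2)^{1/2}$.
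The entropy of a state is $S(\rho)=-\tr\rho\ln\rho$.
For a finite-valued random variable $X$ and states $\rho_x$, we write
\[
\bar\rho=\E\rho_X,\qquad \chi=S(\bar\rho)-\E S(\rho_X).
\]
The \emph{Holevo quantity} $\chi$ is non-negative because $S$ is concave, and it is at most $k$ for $k$-qubit states.

\begin{fact}[Gibbs variational principle]\label{f:gibbs}
For every Hermitian $H$ and every state $\tau$, we have $\ln\tr e^H\ge\tr(H\tau)+S(\tau)$, with equality for $\tau=e^H/\tr e^H$.
\end{fact}

\begin{fact}\label{f:holevo}
If $X$ takes $m$ values and $d=\max_{x,x'}\|\rho_x-\rho_{x'}\|_1$, then
\[
\tfrac12\,\E\|\rho_X-\bar\rho\|_1^2\le\chi\le c_m\sqrt d,
\]
where $c_m$ depends only on $m$.
\end{fact}

The first inequality is the quantum Pinsker inequality.
The second follows from the Alicki--Fannes--Winter inequality \cite{Win}, applied to the classical--quantum state and the product of its marginals.
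It gives $\chi\le2a\ln m+(1+a)\ln(1+a)-a\ln a$ with $a=d/2$.

On a finite probability space, let $N_\theta F=\theta F+(1-\theta)\E F$.

\begin{fact}[Hypercontractivity, {\cite[Chapters 9 and 10]{OD}}]\label{f:hyper}
For every finite probability space and every $0<\theta<1$, there is $r\in(1,2)$ such that $\|N_\theta^{\otimes m}F\|_{L^2}\le\|F\|_{L^r}$ for all $m$ and all real functions $F$ on the $m$-fold product.
For a uniform bit one can take $r=1+\theta^2$.
\end{fact}

For $x\in\{-1,1\}^m$ and $T\subseteq[m]$, let $x^T=\prod_{i\in T}x_i$.
The Fourier coefficients of an operator-valued function $\rho$ on this cube are $\hat\rho(T)=\E_x[x^T\rho(x)]$.

\begin{fact}[{\cite[Lemma 6]{BRW}}]\label{f:brw}
If every $\rho(x)$ is a $k$-qubit state and $0\le\gamma\le1$, then $\sum_T\gamma^{|T|}\|\hat\rho(T)\|_1^2\le2^{2\gamma k}$.
In particular, for $k\ge1$, taking $\gamma=1/k$ gives $\sum_{|T|=2}\|\hat\rho(T)\|_1^2\le4k^2$.
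\end{fact}

\section{The function Shape}

Index $2n$ coordinates by $\{1,2\}\times\mathbb Z_n$.
For $c\in\mathbb Z_n$, let
\[
M_c=\bigl\{\{(1,j-c),(2,j)\}:j\in\mathbb Z_n\bigr\}.
\]
These $n$ perfect matchings are pairwise edge-disjoint.
In this section the inputs $x,y$ are strings of $2n$ signs, and $d_c(x,y)$ is the number of edges $e\in M_c$ with $x^ey^e=-1$.
In this notation, the function of \cite{Gav16} is
\[
\Shape_n(x,y)=
\begin{cases}
1&\text{if }d_c(x,y)\le2n/5\text{ for some }c,\\
0&\text{if }7n/15\le d_c(x,y)\le8n/15\text{ for all }c,
\end{cases}
\]
and it is undefined elsewhere.
Besides the entangled SMP protocol of \cite{Gav16}, it has an unentangled one-way protocol of cost in $O(\log^2n)$ \cite[Lemma 3.1]{Gav26a}, in either direction by symmetry.
A lower bound must therefore use the shortness of both messages.

\subsection{Lower bound for Shape}

Put $q=2^{-1/2}$.
For a function $\rho$ on the cube and a pair $e$ of coordinates, define
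\[
\rho_e(x)=\sum_{T\supseteq e}q^{|T|}\,\hat\rho(T)\,x^{T\setminus e}.
\]

\begin{lemma}\label{lem:pointwise}
If the values of $\rho$ are $k$-qubit states, $k\ge1$, then $\sum_e\|\rho_e(x)\|_1^2\le136k^2$ for every $x$.
\end{lemma}

\begin{proof}
Independently for each coordinate $i$, fix it to $x_i$ with probability $q$ and leave it free otherwise.
Let $\rho'$ be the resulting restriction of $\rho$.
A set $T\supseteq e$ contributes $\hat\rho(T)x^{T\setminus e}$ to $\widehat{\rho'}(e)$ exactly when $e$ is free and $T\setminus e$ is fixed, and no other set contributes.
Hence
\[
\E\,\widehat{\rho'}(e)=(1-q)^2q^{-2}\rho_e(x).
\]
Jensen's inequality and Fact~\ref{f:brw}, applied to $\rho'$, give
\[
\sum_e\|\rho_e(x)\|_1^2
\le\Bigl(\frac q{1-q}\Bigr)^4\,\E\sum_e\|\widehat{\rho'}(e)\|_1^2
\le(1+\sqrt2)^4\cdot4k^2\le136k^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:shape}
$\Qs(\Shape_n)\in\Omega(\sqrt n)$ and $\Rs(\Shape_n)\in O(\sqrt{n\log n})$.
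\end{theorem}

\begin{proof}
\ruin{The distributions}
Let $\nu$ be uniform on all input pairs, and let $\nu_c$ have density $\prod_{e\in M_c}(1+\frac14x^ey^e)$ with respect to $\nu$.
Under $\nu$ every $d_c$ is binomial with parameters $n,1/2$.
Under $\nu_c$ the value $d_c$ is binomial with parameters $n,3/8$.
By Hoeffding's inequality and the union bound, $\nu$ produces a $0$-input and $\nu_c$ produces a $1$-input, each with probability $1-o(1)$.

\ruin{The referee's state}
Fix the public coins of a protocol of cost $k\ge1$.
Let $\omega$ and $\omega_c$ be the averages of $\rho(x)\otimes\sigma(y)$ under $\nu$ and $\nu_c$.
Expanding the density gives
\[
\omega_c-\omega=\sum_Tq^{2|T|}\,\hat\rho(T)\otimes\hat\sigma(T),
\]
where $T$ ranges over the non-empty unions of edges of $M_c$.
Order these edges and group the terms by the last edge $e$ of $T$.
This yields
\[
\omega_c-\omega=\sum_{e\in M_c}\E_\nu\Bigl[\,\prod_{e'\in M_c,\ e'<e}(1+x^{e'}y^{e'})\cdot\rho_e(x)\otimes\sigma_e(y)\Bigr].
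\]
The product over $e'$ is a probability density under which both $x$ and $y$ have uniform marginals.
Therefore
\[
\|\omega_c-\omega\|_1\le\frac12\sum_{e\in M_c}\bigl(\E_x\|\rho_e(x)\|_1^2+\E_y\|\sigma_e(y)\|_1^2\bigr).
\]
The matchings are edge-disjoint, so Lemma~\ref{lem:pointwise} gives
\begin{equation}\label{eq:shape}
\frac1n\sum_c\|\omega_c-\omega\|_1\le\frac{136k^2}n.
\end{equation}
For a correct protocol, the average of the left side over the coins is at least $2/3-o(1)$.
Hence $k\in\Omega(\sqrt n)$.

\ruin{Sampling}
The players publicly select each coordinate with probability $C\sqrt{(\log n)/n}$, for a large constant $C$, and send the selected signs.
They abort if twice the expected number is exceeded.
The edges of a fixed $M_c$ are disjoint, so each is selected entirely with probability $C^2(\log n)/n$, independently of the others.
By Chernoff--Hoeffding bounds and a union bound over $c$, the selected edges determine every $d_c/n$ to within $1/40$ with probability $1-o(1)$.
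This separates $2/5$ from $7/15$.
\end{proof}

\section{Overview of the simulation}

Given $z$, we feed the players random inputs whose $i$-th coordinates are correlated in a way that depends only on $z_i$.
Each player's input, taken alone, is independent of $z$.
We want to reproduce the referee's average state while reading few bits of $z$.

We eliminate the coordinates one at a time.
If a coordinate has a weak effect on Alice's message, we replace it by a pair of correlated variables, one for each player.
Usually both variables are zero, and then $z_i$ is not needed.
With a small probability $p$ they are large, and then we read $z_i$.
The messages must remain valid states under this amplification, so linear extrapolation is not available.
We use Gibbs states whose Hamiltonians are linear in the new variables and solve a convex programme.

After many replacements the messages depend on the remaining coordinates in a complicated way, and their sensitivity to these coordinates could grow.
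Entropy rules this out.
The original inputs are imperfectly correlated, so better correlated new variables can produce the same joint effect with a smaller effect on each message.
Every replacement then raises the entropy of the messages by a constant fraction of the information that they held about the eliminated coordinate.
The entropy of $k$ qubits cannot rise by more than $k$, and this single budget pays for both the queries and the errors.

One difficulty remains.
The probability $p$ is chosen from the \emph{average} effect of the coordinate, while for rare values of the later coordinates the effect can be much larger.
By hypercontractivity, such rare events on one side are too weakly correlated with the other side to matter.

\section{Connected sources}

A \emph{source} is a triple $(X,Y_0,Y_1)$ of finite-valued random variables in which $Y_0$ and $Y_1$ are identically distributed.
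Let $\alpha$ and $\beta$ be the distributions of $X$ and $Y_0$, with supports $\mathcal X$ and $\mathcal Y$, and write $\mathbf Y=(Y_0,Y_1)$.
Call $x,x'\in\mathcal X$ \emph{adjacent} if some value of $\mathbf Y$ occurs with positive probability together with each of them.
The source is \emph{connected} if the resulting graph on $\mathcal X$ is connected.
Let $\mu_a$ be the distribution of $(X,Y_a)$, and put $\mu_z=\bigotimes_i\mu_{z_i}$ for a binary string $z$.

We need two examples.
\begin{itemize}
\item In the \emph{index source}, $Y_0$ is uniform on the six non-constant strings in $\{0,1\}^3$, the string $Y_1$ is its complement, and $X$ is a uniformly random position at which $Y_0$ is zero.
Bit number $X$ of $Y_a$ equals $a$.
Any two positions are zeros of a common non-constant string, so this source is connected.
\item In the \emph{$\varepsilon$-noisy XOR source}, where $0<\varepsilon<1/2$, the bit $X$ is uniform and $Y_a=X\oplus a\oplus E$ for an independent bit $E$ with $\Pr[E=1]=\varepsilon$.
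This source is also connected.
\end{itemize}

Until the end of Section~\ref{sec:sim} we fix a connected source.
The letter $C$ denotes positive constants that depend only on this source and may change from line to line.
Choose real orthonormal bases $1,e_1,\ldots,e_s$ of $L^2(\alpha)$ and $1,f_1,\ldots,f_{s'}$ of $L^2(\beta)$.
Define the $s\times s'$ matrices
\[
K_a(j,l)=\E[e_j(X)f_l(Y_a)]\qquad(a\in\{0,1\}).
\]
For families of states $(\rho_x)_{x\in\mathcal X}$ and $(\sigma_y)_{y\in\mathcal Y}$, put $\hat\rho_j=\E[e_j(X)\rho_X]$ and $\hat\sigma_l=\E[f_l(Y_0)\sigma_{Y_0}]$.
Expanding both families in these bases gives
\begin{equation}\label{eq:joint}
\E[\rho_X\otimes\sigma_{Y_a}]=\bar\rho\otimes\bar\sigma+\sum_{j,l}K_a(j,l)\,\hat\rho_j\otimes\hat\sigma_l.
\end{equation}

\begin{lemma}\label{lem:source}
There are $\theta,t\in(0,1)$ such that $\|K_0\|,\|K_1\|\le\theta^2$ and, for $r=2/(1+t)$,
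\begin{equation}\label{eq:two-function}
\E_{(u,v)\sim\mu_z}[F(u)G(v)]\le\|F\|_{L^r}\|G\|_{L^r}
\end{equation}
for all binary strings $z$ and all real functions $F,G$.
For the $\varepsilon$-noisy XOR source one can take $t=\varepsilon$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $\|K_a\|\le1$.
Equality would give mean-zero functions $F,G$ of unit norm with $F(X)=G(Y_a)$ almost surely.
Then $F$ would agree on adjacent points and would be constant, which is impossible.
So $\|K_a\|\le\theta^2$ for some $\theta\in(0,1)$ and both $a$.

In the chosen bases, the bilinear form $\E_{\mu_a}[FG]$ has the matrix
\[
1\oplus K_a=(1\oplus\theta I)\,(1\oplus\theta^{-2}K_a)\,(1\oplus\theta I).
\]
The outer factors represent $N_\theta$, and the middle one is a contraction.
Taking tensor products, we bound the left side of \eqref{eq:two-function} by $\|N_\theta^{\otimes m}F\|_{L^2}\|N_\theta^{\otimes m}G\|_{L^2}$, where $m$ is the length of $z$.
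Now apply Fact~\ref{f:hyper} to $\alpha$ and $\beta$ and take the larger exponent.
For the noisy XOR source we may take $\theta^2=1-2\varepsilon$, and $1+\theta^2\le2/(1+\varepsilon)$.
\end{proof}

We fix these $\theta$, $t$ and $r$.

\section{Replacing one coordinate}

For Hermitian $H$, let $\Phi(H)=\ln\tr e^H$ and $\Gamma(H)=e^H/\tr e^H$.
We write $D$ for the derivative with respect to $H$.
The following standard estimates hold in every dimension.

\begin{lemma}\label{lem:taylor}
For all Hermitian $H$ and $V$,
\begin{align}
\|D\Gamma(H)[V]\|_1&\le2\|V\|,\label{eq:t1}\\
\|\Gamma(H+V)-\Gamma(H)-D\Gamma(H)[V]\|_1&\le3\|V\|^2,\label{eq:t2}\\
\bigl|\Phi(H+V)-\Phi(H)-D\Phi(H)[V]-\tfrac12D^2\Phi(H)[V,V]\bigr|&\le\|V\|^3.\label{eq:t3}
\end{align}
\end{lemma}

\begin{proof}
Put $Z(H)=\tr e^H$.
Duhamel's formula gives
\[
D^mZ(H)[V_1,\ldots,V_m]=\sum_{\pi}\int\tr\bigl(e^{u_0H}V_{\pi(1)}e^{u_1H}\cdots V_{\pi(m)}e^{u_mH}\bigr)\,du.
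\]
Here $\pi$ ranges over the permutations of $[m]$, and $u$ ranges over the simplex $u_j\ge0$, $\sum_ju_j=1$, of measure $1/m!$.
H\"older's inequality with Schatten exponents $1/u_j$ bounds each integrand, and hence the whole expression, by $Z(H)\prod_j\|V_j\|$ in absolute value.
Differentiating $\Phi=\ln Z$, we see that the multilinear forms $D^2\Phi(H)$ and $D^3\Phi(H)$ have norms at most $1+1=2$ and $1+3+2=6$.
Since $D\Phi(H)[W]=\tr(\Gamma(H)W)$, duality gives \eqref{eq:t1} and $\|D^2\Gamma(H)[V,V]\|_1\le6\|V\|^2$.
Taylor's theorem gives \eqref{eq:t2} and \eqref{eq:t3}.
\end{proof}

For $0<p\le1$, a \emph{$p$-sparse Gaussian} is a random vector $\xi=bg/\sqrt p$, where $g$ is a standard Gaussian vector and $b$ is an independent bit with $\Pr[b=1]=p$.
In $\mathbb R^s$ it has the same mean and covariance as $(e_1(X),\ldots,e_s(X))$.
With $|\xi|=\sum_j|\xi_j|$, it satisfies
\begin{equation}\label{eq:moments}
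\E|\xi|^3\le C/\sqrt p,\qquad\E|\xi|^4\le C/p.
\end{equation}

The next lemma is the core of the argument.
We state it for Alice; it holds for Bob with $\beta$ and the $f_l$ in place of $\alpha$ and the $e_j$.

\begin{lemma}\label{lem:light}
Let $(\rho_x)_{x\in\mathcal X}$ be states with Holevo quantity $\chi$, let $h>0$, and let $\xi$ be a $p$-sparse Gaussian in $\mathbb R^s$.
There is a continuous state-valued function $\tilde\rho$ on $\mathbb R^s$ such that
\begin{align}
\E\tilde\rho(\xi)&=\bar\rho,\label{eq:mean}\\
\E S(\tilde\rho(\xi))&\ge\E S(\rho_X)+(1-\theta)\chi-Ch^3/\sqrt p.\label{eq:gain}
\end{align}
Moreover, $\tilde\rho(\xi)=\bar\rho+L+R$, where $L=\theta\sum_j\xi_j\hat\rho_j$ and
\begin{equation}\label{eq:linear}
\nn L\le C\sqrt\chi,\qquad
\nn R\le C\bigl(\min\{\chi/h,\sqrt\chi\}+h^2/\sqrt p\bigr).
\end{equation}
\end{lemma}

\begin{proof}
\ruin{The convex programme}
All the $\rho_x$ live on the support of $\bar\rho$, and we restrict every operator to that subspace.
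For Hermitian $H_0,\ldots,H_s$, put $H(\xi)=H_0+\sum_{j\ge1}\xi_jH_j$.
Minimise
\[
J=\E\,\Phi(H(\xi))-\tr(H_0\bar\rho)-\theta\sum_{j\ge1}\tr(H_j\hat\rho_j)
\]
subject to $\tr H_0=0$ and $\|H_j\|\le h$ for $j\ge1$.

The minimum is attained.
Indeed, the last sum is bounded on the feasible set, and convexity of $\Phi$ gives $\E\Phi(H(\xi))\ge\Phi(H_0)\ge\lambda_{\max}(H_0)$.
As $\bar\rho$ is positive definite, $\lambda_{\max}(H_0)-\tr(H_0\bar\rho)$ tends to infinity with $\|H_0\|$ on traceless $H_0$.
Fix the minimiser of least Hilbert--Schmidt norm, a choice that is measurable in the data, and set
\[
\tilde\rho(\xi)=\Gamma(H(\xi)).
\]

\ruin{Optimality}
The gradient of $J$ in $H_0$ is $\E\tilde\rho(\xi)-\bar\rho$.
It is traceless and orthogonal to all traceless Hermitian operators, which proves \eqref{eq:mean}.
For $j\ge1$, the gradient in $H_j$ is
\[
\Delta_j=\E[\xi_j\tilde\rho(\xi)]-\theta\hat\rho_j.
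\]
By first-order optimality, $H_j$ minimises $V\mapsto\tr(V\Delta_j)$ over the Hermitian $V$ with $\|V\|\le h$.
Hence $\tr(H_j\Delta_j)=-h\|\Delta_j\|_1$.
The equality case of Fact~\ref{f:gibbs} now gives
\begin{equation}\label{eq:identity}
\E S(\tilde\rho(\xi))=\E\,\Phi(H(\xi))-\E\tr\bigl(H(\xi)\tilde\rho(\xi)\bigr)=J+h\sum_{j\ge1}\|\Delta_j\|_1.
\end{equation}

\ruin{The entropy}
The vectors $\xi$ and $e(X)=(e_1(X),\ldots,e_s(X))$ have equal first and second moments.
Expanding $\Phi$ around $H_0$ and using \eqref{eq:t3} and \eqref{eq:moments}, we obtain
\[
\E\,\Phi(H(\xi))\ge\E\,\Phi(H(e(X)))-Ch^3/\sqrt p.
\]
Apply Fact~\ref{f:gibbs} to $H(e(x))$ and the state $\tau_x=\theta\rho_x+(1-\theta)\bar\rho$.
Since $\E\tau_X=\bar\rho$ and $\E[e_j(X)\tau_X]=\theta\hat\rho_j$, the resulting linear terms cancel those of $J$.
Concavity of $S$ then gives
\begin{equation}\label{eq:J}
J\ge\E S(\tau_X)-Ch^3/\sqrt p\ge S(\bar\rho)-\theta\chi-Ch^3/\sqrt p.
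\end{equation}
Together with \eqref{eq:identity}, this proves \eqref{eq:gain}.
On the other hand, \eqref{eq:mean} implies $\E S(\tilde\rho(\xi))\le S(\bar\rho)$.
So \eqref{eq:identity} and \eqref{eq:J} also give
\begin{equation}\label{eq:delta}
\sum_{j\ge1}\|\Delta_j\|_1\le\chi/h+Ch^2/\sqrt p.
\end{equation}

\ruin{Approximate linearity}
We have $\hat\rho_j=\E[e_j(X)(\rho_X-\bar\rho)]$.
The Cauchy--Schwarz inequality and Fact~\ref{f:holevo} give $\|\hat\rho_j\|_1\le\sqrt{2\chi}$, which proves the bound on $L$.

Put $T_j=D\Gamma(H_0)[H_j]$.
By \eqref{eq:t1}, \eqref{eq:t2} and \eqref{eq:moments},
\[
\tilde\rho(\xi)=\Gamma(H_0)+\sum_j\xi_jT_j+W,
\qquad\|T_j\|_1\le2h,\qquad\nn W\le Ch^2/\sqrt p.
\]
Taking expectations gives $\bar\rho=\Gamma(H_0)+\E W$, and so
\[
R=\sum_j\xi_j(T_j-\theta\hat\rho_j)+W-\E W.
\]
It remains to bound $T_j-\theta\hat\rho_j$.
This operator equals $\Delta_j-\E[\xi_jW]$, so by \eqref{eq:delta} its trace norm is at most $\chi/h+Ch^2/\sqrt p$.
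That suffices when $\chi\le h^2$.
When $\chi>h^2$, we use instead the bound $2h+\sqrt{2\chi}\le4\sqrt\chi$.
\end{proof}

A coordinate with a strong effect will always be read, but it must also be paid for with entropy.

\begin{lemma}\label{lem:heavy}
Let $(\rho_x)_{x\in\mathcal X}$ be states with Holevo quantity $\chi$, and put $\rho^{\mathbf Y}=\E[\rho_X\mid\mathbf Y]$.
Then $\E S(\rho^{\mathbf Y})\ge\E S(\rho_X)+\chi^4/C$.
\end{lemma}

\begin{proof}
Fact~\ref{f:holevo}, applied conditionally on $\mathbf Y$, gives
\[
\E S(\rho^{\mathbf Y})-\E S(\rho_X)\ge\tfrac12\,\E\|\rho_X-\rho^{\mathbf Y}\|_1^2.
\]
Let $d=\max_{x,x'}\|\rho_x-\rho_{x'}\|_1$.
By connectivity, some adjacent $x,x'$ satisfy $\|\rho_x-\rho_{x'}\|_1\ge d/|\mathcal X|$.
Take a value $\mathbf y$ that occurs with both.
One of $\rho_x,\rho_{x'}$ is at distance at least $d/(2|\mathcal X|)$ from $\rho^{\mathbf y}$.
Every atom of the source has probability at least $1/C$, so the right side above is at least $d^2/C$.
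Finally, $d\ge\chi^2/C$ by Fact~\ref{f:holevo}.
\end{proof}

\section{Simulating the referee's state}\label{sec:sim}

\begin{theorem}\label{thm:sim}
Let $\rho$ and $\sigma$ be state-valued functions on $\mathcal X^n$ and $\mathcal Y^n$.
Suppose that their Holevo quantities under $\alpha^{\otimes n}$ and $\beta^{\otimes n}$ sum to at most $k$, where $k\ge1$.
For every $0<\delta\le1$, there is a non-adaptive randomised algorithm that reads at most $C(k/\delta)^{33/t}$ bits of $z\in\{0,1\}^n$ and outputs classical descriptions of two states $A,B$ such that, for every $z$,
\[
\bigl\|\E[A\otimes B]-\E_{(x,y)\sim\mu_z}[\rho(x)\otimes\sigma(y)]\bigr\|_1\le\delta.
\]
\end{theorem}

\begin{proof}
Put $\Lambda=(C_0k/\delta)^{1/t}$, where $C_0\ge1$ is a sufficiently large constant that depends only on the source.

\ruin{The algorithm}
After step $i$ we hold random state-valued functions $A_i$ on $\mathcal X^{n-i}$ and $B_i$ on $\mathcal Y^{n-i}$.
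We start with $A_0=\rho$ and $B_0=\sigma$, and we output the states $A_n$ and $B_n$.

Consider step $i$.
For $u\in\mathcal X^{n-i}$, let $\chi(u)$ be the Holevo quantity of the family $x\mapsto A_{i-1}(x,u)$ under $\alpha$.
For $v\in\mathcal Y^{n-i}$, let $\chi'(v)$ be that of $y\mapsto B_{i-1}(y,v)$ under $\beta$.
With $u\sim\alpha^{\otimes(n-i)}$ and $v\sim\beta^{\otimes(n-i)}$, put
\[
w=\E_u\chi(u),\qquad w'=\E_v\chi'(v),\qquad p=\Lambda^8w,\qquad h=\Lambda\sqrt w.
\]
These quantities depend on $i$ and on the earlier random choices.
The step is \emph{heavy} if $p>1$ and \emph{light} otherwise.

\begin{itemize}
\item In a heavy step, draw $\mathbf Y=(Y_0,Y_1)$ from the source, read $z_i$, and set
\[
A_i(u)=\E[A_{i-1}(X,u)\mid\mathbf Y],\qquad B_i(v)=B_{i-1}(Y_{z_i},v).
\]
\item In a light step with $w>0$, draw a bit $b$ with $\Pr[b=1]=p$ and standard Gaussians $g\in\mathbb R^s$, $g'\in\mathbb R^{s'}$, all independently.
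If $b=0$, put $\xi=0$ and $\zeta=0$.
If $b=1$, read $z_i$, let $M=\theta^{-2}K_{z_i}$, and put
\[
\xi=g/\sqrt p,\qquad
\zeta=\bigl(M^{\mathsf T}g+(I-M^{\mathsf T}M)^{1/2}g'\bigr)/\sqrt p.
\]
This is well defined because $\|M\|\le1$.
Both $\xi$ and $\zeta$ are $p$-sparse Gaussians, and
\begin{equation}\label{eq:cov}
\theta^2\,\E[\xi_j\zeta_l]=K_{z_i}(j,l).
\end{equation}
For every $u$ and $v$, apply Lemma~\ref{lem:light} with these $h$ and $p$ to $A_{i-1}(\cdot,u)$ and $B_{i-1}(\cdot,v)$.
Call the resulting functions $\tilde\rho_u$ and $\tilde\sigma_v$, and set
\[
A_i(u)=\tilde\rho_u(\xi),\qquad B_i(v)=\tilde\sigma_v(\zeta).
\]
\item In a light step with $w=0$, read nothing and average the first argument of $A_{i-1}$ over $\alpha$ and that of $B_{i-1}$ over $\beta$.
\end{itemize}

The functions $A_i$, the values $w$ and the bits $b$ are generated without using $z$ or the functions $B_i$.
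They determine which positions are read.
We can therefore run all the steps on Alice's side first, then read the positions, and then run Bob's side.
Thus the algorithm is non-adaptive.
From now on $z$ is fixed.

\ruin{The entropy budget}
Let $P_i=\E[S(A_i(u))+S(B_i(v))]$, where the expectation is over $u$, $v$ and the algorithm's choices.
Every step preserves the averages $\E A_i(u)$ and $\E B_i(v)$; for light steps with $w>0$ this is \eqref{eq:mean}.
By concavity,
\[
P_n-P_0\le S(\E\rho(x))+S(\E\sigma(y))-P_0\le k.
\]

Condition on the choices made before step $i$.
In a light step with $w>0$ we have $h^3/\sqrt p=w/\Lambda$.
By \eqref{eq:gain}, the expected entropy rises by at least
\[
(1-\theta)(w+w')-Cw/\Lambda\ge\tfrac12(1-\theta)(w+w'),
\]
provided that $C_0$ is large enough.
If $w=0$, it rises by exactly $w'$.
In a heavy step Bob's expected entropy is unchanged.
By Lemma~\ref{lem:heavy} and Jensen's inequality, Alice's rises by at least $w^4/C\ge\Lambda^{-32}/C$.
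All these increments are non-negative, and summing them gives
\begin{equation}\label{eq:budget}
\E\sum_{\text{light steps}}(w+w')\le Ck,\qquad
\E[\text{number of heavy steps}]\le Ck\Lambda^{32}.
\end{equation}
A light step reads a bit with probability $\Lambda^8w$.
So the expected number of bits read is at most $Ck\Lambda^{32}$.

\ruin{The error of one step}
Let
\[
\Psi_i=\E[A_i(u)\otimes B_i(v)],
\]
where $(u,v)\sim\mu_{z_{i+1}}\otimes\cdots\otimes\mu_{z_n}$ is independent of the algorithm's choices.
We have to compare $\Psi_n$ with $\Psi_0$.
Again condition on the choices before step $i$, and define
\[
\operatorname{err}(u,v)=\bigl\|\E[A_i(u)\otimes B_i(v)]-\E[A_{i-1}(X,u)\otimes B_{i-1}(Y_{z_i},v)]\bigr\|_1.
\]
The first expectation is over the choices of step $i$, and the second is over the source.
This error vanishes in a heavy step because $Y_{z_i}$ is a function of $\mathbf Y$.
It also vanishes when $w=0$, since then $A_{i-1}(x,u)$ does not depend on $x$.

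In the remaining case, use Lemma~\ref{lem:light} to write
\[
A_i(u)=\bar\rho+L+R,\qquad B_i(v)=\bar\sigma+L'+R'.
\]
Both $L+R$ and $L'+R'$ have mean zero.
By \eqref{eq:joint} and \eqref{eq:cov},
\[
\bar\rho\otimes\bar\sigma+\E[L\otimes L']=\E[A_{i-1}(X,u)\otimes B_{i-1}(Y_{z_i},v)].
\]
The Cauchy--Schwarz inequality therefore gives
\[
\operatorname{err}(u,v)\le\nn L\nn{R'}+\nn R\nn{L'}+\nn R\nn{R'}.
\]
Put $m=\min\{\chi/h,\sqrt\chi\}$, a function of $u$, and $m'=\min\{\chi'/h,\sqrt{\chi'}\}$, a function of $v$.
Put also $\kappa=h^2/\sqrt p=\sqrt w/\Lambda^2$.
Then \eqref{eq:linear} yields
\begin{equation}\label{eq:err}
\operatorname{err}\le C\Bigl(\sqrt\chi\,m'+m\sqrt{\chi'}+\kappa\bigl(\sqrt\chi+\sqrt{\chi'}\bigr)+\kappa^2\Bigr).
\end{equation}

\ruin{Averaging over the later coordinates}
The terms of \eqref{eq:err} that contain $\kappa$ have average at most $C(w+w')/\Lambda^2$.
For the other two terms, recall that $1/r=(1+t)/2$ and note that
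\[
m\le(\chi/h)^t(\sqrt\chi)^{1-t}=h^{-t}\chi^{1/r}.
\]
Hence $\|m\|_{L^r}\le h^{-t}w^{1/r}$.
Also $\|\sqrt\chi\|_{L^r}\le\|\sqrt\chi\|_{L^2}=\sqrt w$.
The same bounds hold for $m'$ and $\chi'$ with $w'$ in place of $w$.
Since $h^{-t}=\Lambda^{-t}w^{-t/2}$, inequality \eqref{eq:two-function} gives
\[
\E\bigl[m\sqrt{\chi'}\bigr]\le\Lambda^{-t}\sqrt{ww'},\qquad
\E\bigl[\sqrt\chi\,m'\bigr]\le\Lambda^{-t}w^{(1-t)/2}(w')^{(1+t)/2}.
\]
Both right sides are at most $\Lambda^{-t}(w+w')$.
Consequently, every light step has $\E_{u,v}\operatorname{err}(u,v)\le C\Lambda^{-t}(w+w')$.
By the triangle inequality and \eqref{eq:budget},
\[
\|\Psi_n-\Psi_0\|_1\le Ck\Lambda^{-t}=C\delta/C_0\le\delta/2
\]
for large enough $C_0$.

\ruin{The worst-case cost}
If more than $4/\delta$ times the expected number of positions are selected, read nothing and output fixed states.
By Markov's inequality this happens with probability at most $\delta/4$, so it adds at most $\delta/2$ to the error.
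The algorithm now reads at most $C(k/\delta)\Lambda^{32}\le C(k/\delta)^{33/t}$ bits.
\end{proof}

The theorem has no analogue for entangled players.
The distributions $\nu$ and $\nu_c$ in the proof of Theorem~\ref{thm:shape} are mixtures of distributions $\mu_z$ of the $1/4$-noisy XOR source.
Entangled players can tell $\nu$ from the average of the $\nu_c$ at poly-logarithmic cost \cite{Gav16}, while sampling cannot, by \eqref{eq:shape}.

\section{Lifted problems and XOR problems}

For $x\in[3]$ and $y\in\{0,1\}^3$, let $\Ind(x,y)$ be bit number $x$ of $y$.
For a problem $F$ on $n$-bit strings, $F\circ\Ind$ asks the players to solve $F$ on the string $(\Ind(x_1,y_1),\ldots,\Ind(x_n,y_n))$.

\begin{theorem}\label{thm:lifting}
There is an absolute constant $c$ such that, for every problem $F$ and all $0<\eta,\delta<1$,
\[
\tfrac15\,\Rs_{\eta+\delta}(F\circ\Ind)\le\Rna_{\eta+\delta}(F)\le\left(\frac{\Qs_\eta(F\circ\Ind)+2}\delta\right)^{c}.
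\]
In particular, for partial Boolean functions $F$, the quantities $\Qs(F\circ\Ind)$, $\Rs(F\circ\Ind)$ and $\Rna(F)$ are polynomially equivalent.
\end{theorem}

\begin{proof}
For the first inequality, the players answer each query by sending $x_i$ and $y_i$, which takes five bits.

For the second, take a protocol of cost $k$ and use the index source.
Every pair in the support of $\mu_z$ encodes $z$.
So for $z$ in the domain of $F$, the protocol errs on $\mu_z$ with probability at most $\eta$.
The query algorithm samples the public coins and applies Theorem~\ref{thm:sim}, with $k+1$ in place of $k$, to the resulting messages.
It then computes the outcome distribution of the referee's measurement on $A\otimes B$ and samples its answer from that distribution.
The answer is within total variation distance $\delta$ of the protocol's answer.
The source is fixed, so $C$ and $t$ are absolute constants and the stated bound follows.

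For Boolean functions, take $\eta=1/3$ and $\delta=1/12$, and restore the error $1/3$ by a majority vote over a constant number of independent runs.
Together with $\Qs\le\Rs$, this gives the equivalence.
\end{proof}

The second inequality remains true for every gadget that contains $\Ind$ as a submatrix.
An example is the inner product modulo $2$ on three or more bits, where Alice encodes her pointer as a unit vector.

For XOR problems some condition is necessary, since equality is easy for SMP and hard for sampling.
Call $F:\{0,1\}^n\to\mathbb R$ \emph{Lipschitz} if flipping one bit changes it by at most $1/n$.
The relative Hamming distance to an arbitrary non-empty set of strings is such a function.

\begin{theorem}\label{thm:xor}
For all $0<\varepsilon,\delta<1$ there is a constant $C_{\varepsilon,\delta}$ with the following property.
Let $F$ be Lipschitz, let $k\ge1$, and put $N=C_{\varepsilon,\delta}\,k^{66/\varepsilon}$.
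\begin{enumerate}
\item Suppose that a $k$-qubit SMP protocol estimates $F(x\oplus y)$ to within $\gamma$ with error probability at most $\eta$.
Then $N$ non-adaptive classical queries suffice to estimate $F(z)$ to within $\gamma+\varepsilon$ with error probability at most $\eta+\delta$.
\item Suppose that a $k$-qubit SMP protocol distinguishes $F(x\oplus y)\le a$ from $F(x\oplus y)\ge b$ with error probability at most $\eta$.
Then $N$ non-adaptive classical queries suffice to distinguish $F(z)\le a-\varepsilon$ from $F(z)\ge b+\varepsilon$ with error probability at most $\eta+\delta$.
\end{enumerate}
In both cases the query algorithm gives a classical SMP protocol of cost at most $2N$.
\end{theorem}

\begin{proof}
Use the $(\varepsilon/2)$-noisy XOR source, for which we may take $t=\varepsilon/2$.
Under $\mu_z$, the string $x\oplus y$ is obtained by flipping each bit of $z$ independently with probability $\varepsilon/2$.
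By Hoeffding's inequality, $|F(x\oplus y)-F(z)|\le\varepsilon$ except with probability $e^{-\varepsilon^2n/2}$.

If $e^{-\varepsilon^2n/2}>\delta/2$, then $n$ is bounded in terms of $\varepsilon$ and $\delta$, and we read all of $z$.
Otherwise, the protocol's answer on $\mu_z$ solves the stated problem about $z$ with error probability at most $\eta+\delta/2$.
We simulate that answer as in the proof of Theorem~\ref{thm:lifting}, applying Theorem~\ref{thm:sim} with $\delta/2$ in place of $\delta$.
Each query costs the players two bits.
\end{proof}

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{0pt}

\bibitem{AG76}
Rudolf Ahlswede and Peter G\'acs.
Spreading of sets in product spaces and hypercontraction of the Markov operator.
\emph{Annals of Probability}, 4(6):925--939, 1976.

\bibitem{ABK}
Anurag Anshu, Shalev Ben-David, and Srijita Kundu.
On query-to-communication lifting for adversary bounds.
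In \emph{Proceedings of CCC}, 2021. arXiv:2012.03415.

\bibitem{AG23}
Srinivasan Arunachalam and Uma Girish.
Trade-offs between entanglement and communication.
In \emph{Proceedings of CCC}, 2023. arXiv:2306.01233.

\bibitem{BJK}
Ziv Bar-Yossef, T.~S. Jayram, and Iordanis Kerenidis.
Exponential separation of quantum and classical one-way communication complexity.
\emph{SIAM Journal on Computing}, 38(1):366--384, 2008.

\bibitem{BRW}
Avraham Ben-Aroya, Oded Regev, and Ronald de~Wolf.
A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs.
In \emph{Proceedings of FOCS}, 2008. arXiv:0705.3806.

\bibitem{BB}
Shalev Ben-David and Eric Blais.
A tight composition theorem for the randomized query complexity of partial functions.
In \emph{Proceedings of FOCS}, 2020. arXiv:2002.10809.

\bibitem{BCWW}
Harry Buhrman, Richard Cleve, John Watrous, and Ronald de~Wolf.
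Quantum fingerprinting.
\emph{Physical Review Letters}, 87(16):167902, 2001.

\bibitem{CFKMP}
Arkadev Chattopadhyay, Yuval Filmus, Sajin Koroth, Or Meir, and Toniann Pitassi.
Query-to-communication lifting using low-discrepancy gadgets.
arXiv:1904.13056, 2019.

\bibitem{CHHL}
Eshan Chattopadhyay, Pooya Hatami, Kaave Hosseini, and Shachar Lovett.
Pseudorandom generators from polarizing random walks.
\emph{Theory of Computing}, 15(10):1--26, 2019.

\bibitem{Gav16}
Dmytro Gavinsky.
Entangled simultaneity versus classical interactivity in communication complexity.
\emph{IEEE Transactions on Information Theory}, 66(7):4641--4651, 2020. arXiv:1602.05059.

\bibitem{Gav17}
Dmytro Gavinsky.
Quantum versus classical simultaneity in communication complexity.
\emph{IEEE Transactions on Information Theory}, 65(10):6466--6483, 2019. arXiv:1705.07211.

\bibitem{Gav19}
Dmytro Gavinsky.
Bare quantum simultaneity versus classical interactivity in communication complexity.
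\emph{IEEE Transactions on Information Theory}, 67(10):6583--6605, 2021. arXiv:1911.01381.

\bibitem{Gav26a}
Dmytro Gavinsky.
On the quantum communication complexity of total functions.
arXiv:2608.18784, 2026.

\bibitem{Gav26b}
Dmytro Gavinsky.
Asymptotic advantage of quantum one-way and SMP communication for total functions.
arXiv:2611.07318, 2026.

\bibitem{GRT}
Uma Girish, Ran Raz, and Avishay Tal.
Quantum versus randomized communication complexity, with efficient players.
\emph{Computational Complexity}, 31, 2022.

\bibitem{GGJL}
Mika G\"o\"os, Tom Gur, Siddhartha Jain, and Jiawei Li.
Quantum communication advantage in TFNP.
In \emph{Proceedings of STOC}, 2025.

\bibitem{GPW}
Mika G\"o\"os, Toniann Pitassi, and Thomas Watson.
Query-to-communication lifting for BPP.
In \emph{Proceedings of FOCS}, 2017. arXiv:1703.07666.

\bibitem{LRS}
James~R. Lee, Prasad Raghavendra, and David Steurer.
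Lower bounds on the size of semidefinite programming relaxations.
In \emph{Proceedings of STOC}, 2015.

\bibitem{MSS}
Nikhil~S. Mande, Swagato Sanyal, and Suhail Sherif.
One-way communication complexity and non-adaptive decision trees.
In \emph{Proceedings of STACS}, 2022. arXiv:2105.01963.

\bibitem{MOO}
Elchanan Mossel, Ryan O'Donnell, and Krzysztof Oleszkiewicz.
Noise stability of functions with low influences: invariance and optimality.
\emph{Annals of Mathematics}, 171(1):295--341, 2010.

\bibitem{OD}
Ryan O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem{Win}
Andreas Winter.
Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints.
\emph{Communications in Mathematical Physics}, 347:291--313, 2016.

\end{thebibliography}
\end{document}
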